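\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmq}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathcal Q}
\newcommand{\lk}{\operatorname{lk}}

\begin{document}

\title{Existence of infinitely many closed quasigeodesics\\ on every convex surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Pogorelov proved in 1949 that every closed convex surface carries three closed quasigeodesics. We prove that it carries infinitely many. No regularity is assumed. The theorem of Bangert and Franks therefore extends from smooth convex surfaces to all convex surfaces, most of which have no closed geodesic. The proof uses linking numbers and Le Calvez's transverse foliations to find, on smooth approximations, closed geodesics that remain distinct in the limit.
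\end{abstract}

\section{Introduction}

This article is about the closed geodesic problem on convex surfaces that are not smooth. We first state the result, then compare it with earlier work, and then describe the proof.

A \emph{convex surface} $(X,d)$ is the boundary of a convex body in $\R^3$, or a doubly covered convex plane domain, with its intrinsic metric. By Alexandrov's theorem, these are exactly the spheres of nonnegative curvature in the comparison sense. Such a surface need not have a closed locally shortest curve: Gruber \cite{Gru} proved that a typical one has none. The reason is that a limit of geodesics need not be locally shortest.

Alexandrov's quasigeodesics form a larger class, which is stable under limits. A unit speed curve $\beta$ is a \emph{quasigeodesic} if
$$t\mapsto d(y,\beta(t))^2-t^2$$
is concave for every $y\in X$. On a smooth surface these curves are the geodesics. On a polyhedron they are the polygonal lines that leave an angle at most $\pi$ on each side at each point. A \emph{closed quasigeodesic} is a periodic quasigeodesic $b:\R\to X$, and its length $|b|$ is its least period. Two of them are \emph{geometrically distinct} if they do not differ by a change of time $t\mapsto\pm t+t_0$. In particular, iterates are not counted.

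Our main result is the following.

\begin{thm}\label{T:main}
Every convex surface has infinitely many geometrically distinct closed quasigeodesics. More precisely, at least one of the following holds:
\begin{itemize}
\item[i)] there are infinitely many closed quasigeodesics with pairwise different images;
\item[ii)] there is $\kappa>0$ such that, for all large $T$, there are at least $e^{\kappa T}$ geometrically distinct closed quasigeodesics of length at most $T$.
\end{itemize}
\end{thm}

\begin{rmq}
Quasigeodesics can branch, so geometrically distinct ones may have the same image. We obtain ii) when two closed quasigeodesics branch from each other, and i) in all other cases. We do not prove that i) always holds.
\end{rmq}

A closed Alexandrov surface of nonnegative curvature is flat or is covered by a convex surface. So we also have:

\begin{coro}
Every closed Alexandrov surface of nonnegative curvature has infinitely many geometrically distinct closed quasigeodesics.
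\end{coro}

\bigskip

In 1949, Pogorelov \cite{Pog} extended the Lusternik--Schnirelmann theorem by finding three closed quasigeodesics on every convex surface. To our knowledge, three has remained the best lower bound valid for all convex surfaces. Recent work has concentrated on finding one such curve on a polyhedron \cite{DHK,CdM}.

For smooth Riemannian spheres, Bangert \cite{Ban} and Franks \cite{Fra} proved that there are infinitely many closed geodesics. Hingston \cite{Hin} and Albach \cite{Alb} estimated their growth. The theorem has been extended to reversible Finsler metrics \cite{DMMS} and to orbifolds \cite{Lan}, while for geodesics it already fails on spheres of revolution with cone points \cite{BJPS}. These proofs use the geodesic flow, or local Morse theory at a closed geodesic. A general convex surface offers neither: its vertices can be dense, and a quasigeodesic is not determined by its initial direction.

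Approximation by smooth metrics $X_n$ meets two difficulties. The lengths of the closed geodesics of $X_n$ may tend to infinity, as they do for all but three of them on Morse's nearly round ellipsoids \cite{Mor}. Moreover, different closed geodesics of bounded length may converge to iterates of the same curve.

We proceed as follows. If $X$ has only finitely many closed quasigeodesics, we show that linking numbers of closed geodesics of $X_n$ with different limits depend only on $n$, these limits and the multiplicities. We find two simple closed geodesics $\gamma_n,c_n$ whose lengths stay apart. This gap forces closed geodesics with prescribed linking numbers, one for each rational number in an interval. A transverse foliation then lets us choose them so that they collapse neither onto $\gamma_n$ nor onto $c_n$.

Several ingredients are known. The comparison of linking numbers with their Liouville averages is in the spirit of Hutchings \cite{Hut} and of Bechara Senior, Hryniewicz and Salom\~ao \cite{BHS}. The monotonicity of the action along leaves belongs to Le Calvez's theory \cite{LC}; see also \cite{Jol}. The two ends of a leaf are used to detect twist in \cite{Alb}.

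Section \ref{S:pre} collects the background. In Section \ref{S:proof} we prove a statement about smooth spheres and then deduce Theorem \ref{T:main}, treating separately the surfaces that have a point of total angle at most $\pi$.

\section{Preliminaries}\label{S:pre}

\subsection{Convex surfaces and quasigeodesics}

Our references are \cite{Ale,BGP} for convex surfaces, and \cite{PP} and \cite[\S5]{Pet} for quasigeodesics.

The directions at $x\in X$ form a circle of length $\theta(x)\in(0,2\pi]$, in which the directions of shortest paths are dense. We call $x$ a \emph{vertex} if $\theta(x)<2\pi$, and \emph{sharp} if $\theta(x)\le\pi$. There are at most countably many vertices, and no shortest path has a vertex in its interior.

Two directions at $x$ are \emph{polar} if both arcs between them have length at most $\pi$. If $x$ is not a vertex, this means that they are opposite. If $x$ is sharp, any two directions are polar. A direction is polar to itself only at a sharp point.

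\begin{prop}[\cite{PP,Pet}]\label{P:qg}
\begin{itemize}
\item[i)] Being a quasigeodesic is a local property, in time and in space.
\item[ii)] A quasigeodesic $\beta$ has unit tangent vectors $\beta^\pm(t)$, which are the initial velocities of $s\mapsto\beta(t\pm s)$, $s\ge0$. They are polar.
\item[iii)] The concatenation of two quasigeodesics is a quasigeodesic if the two tangent vectors at the junction are polar.
\item[iv)] If convex surfaces converge to a convex surface, every limit of their quasigeodesics is a quasigeodesic.
\end{itemize}
\end{prop}

Let $\alpha,\beta$ be quasigeodesics. A coincidence $\alpha(s)=\beta(t)$ is \emph{tangential} if this point is not a vertex and $\alpha^+(s)=\pm\beta^+(t)$. By ii), the times at which a quasigeodesic visits a given point are isolated. So are the nontangential coincidences $(s,t)$ away from the vertices. Hence \emph{all but countably many coincidences are tangential}.

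\subsection{Smooth approximations}\label{S:approx}

We fix smooth metrics $X_n$ of positive curvature on the space $X$, whose distances $d_n$ converge uniformly to $d$. They are obtained by approximating with smooth convex bodies. By \cite{Ano} we may suppose them bumpy, so that each has finitely many closed geodesics below any given length. By volume comparison, balls of a given radius have area bounded below independently of $n$.

We need Proposition \ref{P:qg} iv) for curves that are only almost geodesic.

\begin{lem}\label{L:almost}
Let $\beta_n:\R\to X_n$ be piecewise smooth unit speed curves. Suppose that their total absolute curvature, corners included, tends to $0$ on every bounded interval. Then every locally uniform limit $\beta$ is a quasigeodesic.
\end{lem}

\begin{proof}
If $f$ is $\lambda$-concave and $C$-Lipschitz on $X_n$, then $(f\circ\beta_n)''\le\lambda+C|k_n|$ as measures, where $k_n$ is the curvature of $\beta_n$. Applied to $d_n(y,\cdot)^2$, this gives the required concavity. It remains to see that the $1$-Lipschitz curve $\beta$ has unit speed.

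Near any point of $X$ there is a function that is a limit of uniformly Lipschitz and uniformly strictly concave functions on $X_n$ \cite[\S7]{Pet}. It is strictly concave along $\beta$. So $\beta$ visits each point only countably many times, and is almost never at a vertex.

Near a point that is not a vertex, given $\varepsilon>0$, take distance coordinates $\Phi=(d(y_1,\cdot),d(y_2,\cdot))$ coming from a sufficiently good strainer \cite{BGP}. Then $\Phi$ is $(1+\varepsilon)$-Lipschitz, and the corresponding maps on $X_n$ satisfy $|(\Phi_n\circ\beta_n)'|\ge1-\varepsilon$ almost everywhere. These derivatives have uniformly bounded variation, so a subsequence converges almost everywhere to $(\Phi\circ\beta)'$. The speed of $\beta$ there is thus at least $(1-\varepsilon)/(1+\varepsilon)$.
\end{proof}

\subsection{Branching}

Let $\Q=\Q(X)$ be the set of \emph{oriented} closed quasigeodesics up to time shift. A bar denotes reversal of time. A \emph{full turn} of $b\in\Q$ is its restriction to an interval of length $|b|$.

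We call $X$ \emph{branched} if two different elements of $\Q$ share an oriented arc. A \emph{switch from $a$ to $b$} is a coincidence $a(s)=b(t)$ at which $a^-(s)$ and $b^+(t)$ are polar.

\begin{lem}\label{L:branch}
\begin{itemize}
\item[i)] If $X$ is branched, then assertion ii) of Theorem \ref{T:main} holds.
\item[ii)] Suppose that $X$ is not branched, and let $a\ne b$ be in $\Q$. Then there cannot be both a switch from $a$ to $b$ and a switch from $b$ to $a$. If $a$ and $b$ have the same image, then $a=\bar b$.
\end{itemize}
\end{lem}

\begin{proof}
i) Let $a\ne b$ agree near $t=0$, and let $\alpha,\beta$ be their full turns starting at $0$. For large $k$, the loops $\alpha^k\beta^k$ and $\beta^k\alpha^k$ are different, and they have the same length. The $2^j$ words of length $j$ in these two loops give different parametrized closed quasigeodesics. Each visits the base point $O(j)$ times, so only $O(j)$ words define the same element of $\Q$.

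ii) With both switches we could form a closed quasigeodesic containing a full turn of $a$ and a full turn of $b$. It would be equal to both. If the images are equal, there is a tangential coincidence. This gives switches in both directions between $a$ and one of $b,\bar b$.
\end{proof}

\subsection{Curve shortening and length bounds}\label{S:csf}

Under the curve shortening flow on a Riemannian sphere, a simple closed curve remains simple and loses length at the rate $\int k^2$. Either it shrinks to a point, or it exists for all time and a subsequence converges smoothly to a simple closed geodesic \cite{Gra}. Its number of intersections with a closed geodesic does not increase \cite{Ang}.

\begin{prop}[Liokumovich--Nabutovsky--Rotman \cite{LNR1,LNR2}]\label{P:LNR}
\begin{itemize}
\item[i)] A Riemannian sphere has a simple closed geodesic of length at most $20$ times its diameter.
\item[ii)] It can be swept out by loops based at any given point, with lengths bounded in terms of its area and diameter.
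\item[iii)] In a Riemannian disk, two complementary boundary arcs are homotopic, with fixed endpoints, through paths with lengths bounded in terms of its area, diameter and perimeter.
\end{itemize}
\end{prop}

\subsection{Transverse foliations}

We use the following form of Le Calvez's theorem.

\begin{thm}[\cite{LC}]\label{T:LC}
Let $G$ be a homeomorphism of a plane $\Pi$ that has finitely many fixed points and preserves a finite measure of full support. Let $J$ be an isotopy from the identity to $G$ that fixes a point $P$. Then $J$ is homotopic to an isotopy $J'$ fixing a finite set $Z\ni P$, and $\Pi\setminus Z$ has an oriented foliation, such that:
\begin{itemize}
\item[-] the $J'$-trajectory of each point of $\Pi\setminus Z$ is homotopic in $\Pi\setminus Z$, with fixed endpoints, to a path positively transverse to the leaves;
\item[-] each leaf joins two different points of $Z\cup\{\infty\}$.
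\end{itemize}
\end{thm}

The set $Z$ is obtained by adding fixed points with contractible trajectory, one at a time, until none is left. The second property says that the foliation is gradient-like. It follows from the Poincar\'e--Bendixson theorem: a closed leaf or an oriented cycle of leaves would be crossed in one direction only, which contradicts recurrence.

\subsection{Birkhoff annuli and linking numbers}\label{S:Birk}

Let $\Sigma$ be a smooth sphere of positive curvature. Its unit tangent bundle $M\simeq\R P^3$ is oriented by $\lambda\wedge d\lambda$, where $\lambda$ is the Liouville form. Disjoint loops in $M$ have a linking number $\lk\in\frac12\Z$. We identify oriented closed geodesics with their tangent lifts. In $\Sigma$ we allow iterates, and $|\sigma|$ denotes the total length.

Let $\gamma,c$ be simple closed geodesics meeting in exactly two points. A diffeomorphism sends them to two great circles. So any two of $\gamma,\bar\gamma,c,\bar c$ have linking number $\frac12$. For a loop $x$ in $V=M\setminus(\gamma\cup\bar\gamma)$, put
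$$u(x)=\lk(x,\gamma),\qquad \bar u(x)=\lk(x,\bar\gamma),\qquad \nu=u+\bar u,\qquad w=\bar u-u .$$

The unit vectors based on $\gamma$ that point to its left form an open annulus $\A$. We orient it by the area form $d\lambda$, which has finite mass. Its oriented boundary is $\gamma+\bar\gamma$, so $\nu$ is the intersection number with $\A$. By Birkhoff \cite{Bir}, every orbit in $V$ meets $\A$ within bounded time, in the future and in the past. The return map $F$ preserves the area and each end.

Let $N$ and $S$ be the ends corresponding to $\gamma$ and $\bar\gamma$. Then $F$ is a homeomorphism of the plane $\Pi=\A\cup\{S\}$, whose point at infinity is $N$. It fixes $S$ and the point $P=c\cap\A$. Choose an isotopy $I$ from the identity to $F$ that fixes both. It identifies $V$ with $\A\times\R/\Z$, so that orbits become trajectories of $I$.

Embed $\Pi\times\R/\Z$ in $S^3$ in the standard untwisted way, and let $\Lambda$ be the linking number in $S^3$. For two closed braids, $\Lambda$ is the total winding of the strands of one around the strands of the other.

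\begin{lem}\label{L:Lambda}
The winding number of $x$ around $S$ is $w(x)$. For disjoint loops $x,x'$ in $V$,
$$\Lambda(x,x')=\lk(x,x')+w(x')\,\bar u(x)-\nu(x')\,u(x).$$
\end{lem}

\begin{proof}
The group $H_1(V)$ is generated by a small positive circle $e$ around $S$ in $\A$, and by $e'=\{y\}\times\R/\Z$ with $y$ near $S$. Both lie in a thin tube around $\bar\gamma$.

In this tube $e$ is homologous to $-\bar\gamma$. Hence $u(e)=-\frac12$, $\nu(e)=0$ and $w(e)=1$. In $V$, the loop $e'$ is homologous to $c$. Hence $u(e')=\frac12$, $\nu(e')=1$ and $w(e')=0$, and $e'$ is homologous to $\bar\gamma$ in the tube. This gives the first assertion, and $[x']=w(x')[e]+\nu(x')[e']$.

If $x'$ bounds in $V$, both linking numbers equal the same intersection number. So $(\Lambda-\lk)(x,x')$ depends only on $[x']$. For $x'=e$ it equals $0+\bar u(x)$. For $x'=e'$ it equals $w(x)-\bar u(x)=-u(x)$.
\end{proof}

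\section{Proof of the main theorem}\label{S:proof}

By Lemma \ref{L:branch}, it is enough to prove that $\Q(X)$ is infinite.

\subsection{Closed geodesics of type $(p,q)$ on a smooth sphere}

We keep the notation of Section \ref{S:Birk} and suppose that $\Sigma$ is bumpy. Put
$$\ell=|\gamma|,\qquad \rho=\frac{|c|-\ell}{2\ell}.$$
A closed geodesic $\sigma$, not an iterate of $\gamma$, $\bar\gamma$ or $c$, has \emph{type $(p,q)$} if
\begin{equation}\label{E:type}
\lk(\sigma,c)-u(\sigma)=p,\qquad u(\sigma)+\bar u(\sigma)=q .
\end{equation}
Conditions a) and b) below will prevent collapse onto $\gamma$ and onto $c$.

\begin{prop}\label{P:twist}
Let $p\in\Z$ and $q\ge1$ be integers such that $p/q$ lies strictly between $0$ and $\rho$. Put $\eta=\ell\,|q\rho-p|$. There is a closed geodesic $\sigma$ of type $(p,q)$ such that:
\begin{itemize}
\item[a)] if $w(\sigma)=p$, then $\big||\sigma|-(p+q)\ell\big|\ge\eta$;
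\item[b)] if $w(\sigma)=0$, then $\big||\sigma|-q|c|\big|\ge\eta$.
\end{itemize}
\end{prop}

\begin{proof}
The map $F^q$ has finitely many fixed points. Let $J$ be $I^q$ followed by $-p$ full rotations around $P$, and apply Theorem \ref{T:LC}.

The winding number of one fixed point around another is the same for $J$ and for $J'$. It is $p$ less than for $I^q$. As $p\ne0$, we have $S\notin Z$. Each $z\in Z$ therefore defines a closed geodesic $\sigma_z$ with $\nu(\sigma_z)=q$. If $z\neq P$, then $\Lambda(\sigma_z,c)=p$, so $\sigma_z$ has type $(p,q)$ by Lemma \ref{L:Lambda}.

For $z\in Z$, define a number, a cycle, and the signed length of this cycle:
$$W(z)=w(\sigma_z)-p,\qquad \Delta_z=\sigma_z+W(z)\bar\gamma-(p+q)\gamma,$$
$$A(z)=\int_{\Delta_z}\lambda=|\sigma_z|+W(z)\ell-(p+q)\ell .$$
Set all three equal to $0$ for $z=N$. Then $W(z)$ is the winding number around $z$ of the $J'$-trajectory of $S$. Moreover, Lemma \ref{L:Lambda} gives
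\begin{equation}\label{E:Delta}
\lk(x,\Delta_z)=\Lambda(x,\sigma_z)-p\,\nu(x)\qquad(z\in Z).
\end{equation}

Let $\phi$ be the leaf through $S$. Label its ends $z_0,z_1\in Z\cup\{N\}$ so that the algebraic number of crossings of a loop with $\phi$ is its winding number around $z_1$ minus its winding number around $z_0$. Here the winding number around $N$ is $0$. The trajectory of $S$ is homotopic to a positively transverse loop that meets $\phi$. Hence
\begin{equation}\label{E:W}
W(z_1)>W(z_0).
\end{equation}
We claim that also
\begin{equation}\label{E:A}
A(z_1)\ge A(z_0).
\end{equation}

Take a smooth rational $2$-chain $C$ in $M$, in general position, with boundary $\Delta_{z_1}-\Delta_{z_0}$. For almost every $y\in\A$, let $f(y)$ be the intersection number of $C$ with the orbit segment from $y$ to $F^q(y)$. By the area formula, $f$ is integrable. By Stokes' theorem,
$$\int_\A f\,d\lambda=q\int_Cd\lambda=q\,\big(A(z_1)-A(z_0)\big).$$

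Almost every $y$ is recurrent for $F^q$. When $F^{qj}(y)$ is near $y$, close the orbit segment between them by a short arc, and call the resulting loop $x$. The $j$-th Birkhoff sum of $f$ at $y$ is $\lk(x,\Delta_{z_1}-\Delta_{z_0})$.

Consider the $(J')^j$-trajectories of the $q$ points $y,F(y),\dots,F^{q-1}(y)$. By (\ref{E:Delta}), their total winding around $z$ is $\lk(x,\Delta_z)$, up to an error bounded independently of $j$. These trajectories are homotopic to paths that cross $\phi$ only positively. So the Birkhoff sums are bounded below along these return times. The Birkhoff average of $f$ is thus nonnegative almost everywhere, which proves (\ref{E:A}).

Now $W(P)=-p$, while $A(P)=2\ell(q\rho-p)$ has the sign of $p$ and has absolute value $2\eta$. Suppose that every $\sigma_z$ with $z\in Z\setminus\{P\}$ violates a) or b). Then every $z\in Z\cup\{N\}$ satisfies one of the conditions
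$$W(z)=0\ \text{ and }\ |A(z)|<\eta,\qquad\qquad W(z)=-p\ \text{ and }\ |A(z)-A(P)|<\eta .$$
By (\ref{E:W}), one end of $\phi$ satisfies the first condition and the other satisfies the second. The differences of $W$ and of $A$ between the ends then have strictly opposite signs. This contradicts (\ref{E:W}) and (\ref{E:A}).
\end{proof}

\subsection{The case where $X$ has no sharp point}\label{S:nosharp}

Throughout this subsection we suppose that $X$ has no sharp point and that $\Q$ is finite. In particular, $X$ is not branched. Also $b\ne\bar b$ for all $b\in\Q$, since otherwise $b^+(t)=b^-(t)$ for some $t$.

By Proposition \ref{P:LNR}, each $X_n$ has a simple closed geodesic $\gamma_n$ of uniformly bounded length $\ell_n$. Passing to a subsequence, $\gamma_n$ converges to some $\gamma_\infty\in\Q$.

\subsubsection{Stability of linking numbers}

We say that closed geodesics $\sigma_n$ of $X_n$ \emph{follow} $b\in\Q$ if every locally uniform limit of curves $\sigma_n(t_n+\cdot)$, along a subsequence, is a time shift of $b$. Their lengths may be unbounded.

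The shifts of $b$ form an embedded circle in $C(\R,X)$, which is a neighborhood retract. So, for large $n$, there are continuous maps
$$\varphi_n:\R/|\sigma_n|\Z\to\R/|b|\Z$$
such that the distance in $C(\R,X)$ from $\sigma_n(t+\cdot)$ to $b(\varphi_n(t)+\cdot)$ tends to $0$, uniformly in $t$. We call $m_n=\deg\varphi_n$ the \emph{multiplicity}. The lifts satisfy $\varphi_n(t+1)-\varphi_n(t)\to1$ uniformly, and therefore
\begin{equation}\label{E:length}
|\sigma_n|=m_n|b|\,(1+o(1)).
\end{equation}

\begin{lem}\label{L:link}
Let $a\ne b$ be in $\Q$, and let $(\alpha_n)$ follow $a$. There are numbers $k_n\in\frac12\Z$ such that every sequence $(\sigma_n)$ following $b$, with multiplicities $m_n$, satisfies
$$\lk(\sigma_n,\alpha_n)=m_nk_n\qquad\text{for large }n.$$
\end{lem}

\begin{proof}
By Lemma \ref{L:branch}, switches between $a$ and $b$ are missing in at least one direction. Reversing time exchanges the two directions. It also preserves linking numbers, because $\xi\mapsto-\xi$ is isotopic to the identity of the unit tangent bundle. So we may suppose that there is no switch from $a$ to $b$.

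Write $f_y=\frac12d(y,\cdot)^2$. Fix $t_0$, and let $\xi$ be either $b^+(t_0)$ or one of the finitely many directions $a^-(s_0)$ with $a(s_0)=b(t_0)$. Then $\xi$ is not polar to $b^+(t_0)$. The midpoint of the longer arc between them makes an angle greater than $\pi/2$ with both. Choose a point $y$ joined to $b(t_0)$ by a unique shortest path, with direction near this midpoint.

By the first variation formula, $f_y\circ b$ has a positive right derivative at $t_0$. If $\xi=a^-(s_0)$, then $f_y\circ a$ has a negative left derivative at $s_0$. By semiconcavity, the derivatives of these functions keep these signs, and stay away from $0$, on two-sided neighborhoods of $t_0$ and $s_0$.

By compactness we get finitely many closed intervals covering $\R/|b|\Z$, each with a nonempty finite set of such points $y$. Let $Y_t$ be the union of the sets attached to the intervals that contain $t$. If the intervals are small enough, there are constants $\delta>0$ and $0<\tau<\kappa$ such that, for all $s$ and $t$,
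\begin{align}
f_y(b(t+\tau))-f_y(b(t))&\ge\kappa\tau&&\text{for all }y\in Y_t,\label{E:b}\\
f_y(a(s-\tau))-f_y(a(s))&\ge\kappa\tau&&\text{for some }y\in Y_t,\ \text{if } d(a(s),b(t))\le2\delta.\label{E:a}
\end{align}

Let $f_y^n=\frac12d_n(y,\cdot)^2$. Its one-sided derivative $Df^n_y$ is lower semicontinuous on $TX_n$. It is concave and positively homogeneous on each tangent plane. For every geodesic $\beta$ of $X_n$ and $r>0$,
\begin{equation}\label{E:conc}
f^n_y(\beta(r))-f^n_y(\beta(0))\le r\,Df_y^n(\dot\beta(0))+r^2/2 .
\end{equation}
For $d(x,b(t))<\delta$, define
$$C_n(x,t)=\{\xi\in T_xX_n:\ Df^n_y(\xi)>0\text{ for all }y\in Y_t\}.$$
This is a convex cone that does not contain $0$. The condition $\xi\in C_n(x,t)$ is open in $(x,t,\xi)$, because $Y_{t'}\subset Y_t$ for $t'$ near $t$. After decreasing $\delta$, the following hold for large $n$.
\begin{itemize}
\item[-] The cone $C_n(x,t)$ is nonempty. By (\ref{E:b}) and (\ref{E:conc}), it contains the direction of any shortest path from $x$ to $b(t+\tau)$.
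\item[-] For the same reason, $\dot\sigma_n(t)\in C_n(\sigma_n(t),\varphi_n(t))$ for all $t$.
\item[-] No velocity vector $\xi$ of $\alpha_n$ belongs to one of these cones. Indeed, (\ref{E:a}) and (\ref{E:conc}) give $Df^n_y(-\xi)>0$ for some $y\in Y_t$, and then $Df^n_y(\xi)<0$ by concavity.
\end{itemize}

With a partition of unity, choose a loop of unit vectors $\hat b_n(t)\in C_n(b(t),t)$. Put $k_n=\lk(\hat b_n,\alpha_n)$.

The loops $\sigma_n$ and $b\circ\varphi_n$ of the surface are joined by a homotopy $H$ with $d(H(s,t),b(\varphi_n(t)))<\delta$. Another partition of unity gives a continuous choice of unit vectors in $C_n(H(s,t),\varphi_n(t))$, equal to $\dot\sigma_n$ at one end and to $\hat b_n\circ\varphi_n$ at the other. This homotopy avoids the tangent lift of $\alpha_n$, which proves the lemma.
\end{proof}

\subsubsection{Geodesics that cross $\gamma_n$ a bounded number of times}

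The return times to the Birkhoff annuli need not be bounded uniformly in $n$. The next two lemmas deal with this.

Let $\gamma$ be a simple closed geodesic of length $\ell$ on a smooth sphere of positive curvature $K$. Let $D$ be a disk bounded by $\gamma$, and let $h$ be the distance to $\gamma$ on $D$. The function $h$ is concave \cite{CG}. The normal exponential map of $\gamma$ has Jacobian in $[0,1]$ as long as the normal geodesics minimize. Almost every nonempty level set of $h$ is a piecewise smooth convex closed curve \cite{Har}, of length at most $\ell$.

\begin{lem}\label{L:collar}
Let $\sigma:[0,3\ell]\to D$ be part of a geodesic arc of $D$ with endpoints on $\gamma$. Suppose that $h\circ\sigma\ge r>0$ and that $h\circ\sigma$ is $\varepsilon$-Lipschitz, with $\varepsilon\le\frac12$. Then
$$\int_{\{h<r\}}K\le4\arcsin\varepsilon .$$
\end{lem}

\begin{proof}
Put $\varepsilon'=\arcsin\varepsilon$. Let $\tau_s$ be the minimizing part of the normal geodesic from $\gamma(s)$. Wherever $\sigma$ meets $\tau_s$, the angle between them differs from $\pi/2$ by at most $\varepsilon'$. Near such an intersection, the time $t$ at which $\sigma$ meets the normal geodesic from $\gamma(s)$ is a smooth function of $s$. At the intersection it satisfies $|dt/ds|\le(1-\varepsilon^2)^{-1/2}$.

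Every point of $\sigma$ lies on some $\tau_s$. So the area formula gives
$$\int_0^\ell\#\{t:\sigma(t)\in\tau_s\}\,ds\ge3\ell\sqrt{1-\varepsilon^2}>2\ell .$$
Hence some $\tau_s$ is met three times, and is crossed in the same direction at two times $t_1<t_2$.

Let $\Gamma$ be the union of $\sigma([t_1,t_2])$ and the segment $\tau$ of $\tau_s$ between $\sigma(t_1)$ and $\sigma(t_2)$. It is a connected finite geodesic graph in $\{h\ge r\}$. The component $\Omega$ of $D\setminus\Gamma$ that contains $\{h<r\}$ is an annulus. By the Gauss--Bonnet formula,
$$\int_\Omega K=\sum_i(\vartheta_i-\pi),$$
where the $\vartheta_i$ are the interior angles of $\Omega$.

An angle greater than $\pi$ can occur only at $\sigma(t_1)$ or $\sigma(t_2)$. If $\tau$ is a point, there is at most one such angle, and it is at most $\pi+2\varepsilon'$. Otherwise there are at most two. They lie on opposite sides of $\tau$, and each is at most $3\pi/2+\varepsilon'$. From such an angle, follow the corresponding side of $\tau$ to the next vertex of $\Gamma$. An edge of $\sigma$ leaves this vertex on that side, so $\Omega$ has an angle at most $\pi/2+\varepsilon'$ there. Each such pair of angles contributes at most $2\varepsilon'$ to the sum.
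\end{proof}

\begin{lem}\label{L:compact}
Let $\sigma_n$ be closed geodesics of $X_n$ that cross $\gamma_n$ a positive and bounded number of times. Then a subsequence follows an element of $\Q$.
\end{lem}

\begin{proof}
If a subsequence has bounded length, this is Proposition \ref{P:qg} iv). So suppose that $|\sigma_n|\to\infty$. The crossings cut $\sigma_n$ into arcs. Passing to a subsequence, their number is constant, and each arc either has bounded length or is \emph{long}, meaning that its length tends to infinity.

We first show that the distance $h_n$ to $\gamma_n$ tends to $0$ uniformly on the long arcs. Suppose instead that its maximum on a long arc is at least $2r>0$, along a subsequence. By concavity, $h_n\ge r$ on a subarc of half the length. On the middle piece of length $3\ell_n$ of this subarc, the Lipschitz constant of $h_n$ tends to $0$. By Lemma \ref{L:collar}, the total curvature of $\{h_n<r\}$, on this side of $\gamma_n$, tends to $0$.

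Given $s\in(0,r)$, take piecewise smooth level curves on this side, at heights $s_n\to s$. They are convex, so their total absolute curvature tends to $0$ by the Gauss--Bonnet formula. Their lengths are at most $\ell_n$. They are also bounded below, since each curve separates two balls of fixed radius. By Lemma \ref{L:almost}, there is a closed quasigeodesic at constant distance $s$ from $\gamma_\infty$. This holds for every $s\in(0,r)$, which contradicts the finiteness of $\Q$.

Let $\mathcal K$ be the set of all limits of curves $\sigma_n(t_n+\cdot)$ along subsequences. By what precedes, there is $T$ such that, for each $\beta\in\mathcal K$, the curve $\beta|_{[0,T]}$ has a subarc of length $3|\gamma_\infty|$ in the image of $\gamma_\infty$. By the area formula, this subarc visits uncountably many points at least three times. At one of these points all the coincidences are tangential, so two of the visits have the same direction. The loop between them closes up to a quasigeodesic. Hence $\beta|_{[0,T]}$ contains a full turn of an element of $\Q$.

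By compactness, there are $\varepsilon_n\to0$ such that every arc of $\sigma_n$ of length $T$ has a subarc $\varepsilon_n$-close to such a full turn. Cut $\sigma_n$ into arcs of lengths between $T$ and $2T$, and select such a subarc in each. We get a cyclic word in the finite alphabet $\Q$. Passing to a subsequence, the set of ordered pairs of consecutive letters does not depend on $n$.

Call a \emph{bridge} any limit of arcs of $\sigma_n$ that run from the start of a selected subarc to the end of the next one. A bridge is a quasigeodesic that begins with a full turn of some letter $b$ and ends with a full turn of a following letter $b'$. Every pair of consecutive letters has a bridge. Since the words are cyclic, each bridge can be completed to a closed quasigeodesic, using other bridges and arcs of elements of $\Q$. As $X$ is not branched, this closed quasigeodesic is $b$, and $b'=b$.

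So there is only one letter $b$, and all bridges are arcs of $b$. Every element of $\mathcal K$ is a union of bridges that overlap in full turns. It is therefore a shift of $b$.
\end{proof}

\subsubsection{A second simple closed geodesic}

The next lemma is a version of the Lusternik--Schnirelmann alternative that survives the passage to the limit.

\begin{lem}\label{L:gap}
After passing to a subsequence, there are $\delta>0$ and simple closed geodesics $c_n$ of $X_n$ that meet $\gamma_n$ in exactly two points and satisfy $\big||c_n|-\ell_n\big|\ge\delta$.
\end{lem}

\begin{proof}
Otherwise there are positive $\delta_n\to0$ such that every simple closed geodesic meeting $\gamma_n$ exactly twice has length within $\delta_n$ of $\ell_n$. Fix $x\in X$ and $r>0$. Let $B_n$ be the ball of $X_n$ with center $x$ and radius $r$.

Identify $X_n$ with the unit sphere by a diffeomorphism that sends $\gamma_n$ to the equator. Consider the circles $\{\langle\cdot,e\rangle=s\}$, where $e$ is a horizontal unit vector and $|s|<1$. The positive side of such a circle is $\{\langle\cdot,e\rangle>s\}$. After adding two poles for $s=\pm1$, the parameters form a $2$-sphere. Its antipodal map $(e,s)\mapsto(-e,-s)$ preserves each circle and exchanges its sides.

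Apply the curve shortening flow of $X_n$. Let $U_+$ (resp. $U_-$) consist of the parameters for which the positive (resp. negative) side shrinks to a point, together with the corresponding pole. These sets are open, because every sufficiently short curve shrinks together with its small side. They are disjoint and antipodal to each other. Let $E$ be the complement of their union.

For a parameter in $E$, the flow exists for all time, and the curves meet $\gamma_n$ at most twice. Two simple closed geodesics of $X_n$ always intersect, by the Gauss--Bonnet formula. So a limit geodesic either has the same image as $\gamma_n$ or crosses it exactly twice. The length thus decreases to a limit in $[\ell_n-\delta_n,\ell_n+\delta_n]$. As $E$ is compact, there is a time $T_n$ at which all these lengths are less than $\ell_n+2\delta_n$.

On $E$, take the area of the part of $B_n$ on the positive side at time $T_n$, minus the area of the part on the negative side. Extend this to an odd continuous function on the parameter sphere. The function
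$$\operatorname{dist}(\cdot,E\cup U_-)-\operatorname{dist}(\cdot,E\cup U_+)$$
is also odd, and it vanishes exactly on $E$. By the Borsuk--Ulam theorem, the two functions have a common zero.

The corresponding curve bisects $B_n$ at time $T_n$, and loses at most $3\delta_n$ of its length afterwards. By the Cauchy--Schwarz inequality,
$$\int_{T_n}^{T_n+1}\!\!\int|k|\le\sqrt{3\delta_n(\ell_n+2\delta_n)}\longrightarrow0 .$$
This integral bounds the area swept out. So, for large $n$, the curve meets $B_n$ throughout this time interval. At a suitable time in the interval, its total absolute curvature tends to $0$.

By Lemma \ref{L:almost}, some closed quasigeodesic passes within distance $r$ of $x$. The union of the elements of $\Q$ is therefore dense in $X$. This is impossible for finitely many closed rectifiable curves.
\end{proof}

\subsubsection{End of the proof in this case}

By Lemma \ref{L:compact}, we may suppose that $(c_n)$ follows some $c_\infty\in\Q$.

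Since $\lk(\gamma_n,\bar\gamma_n)=\frac12$, Lemma \ref{L:link} shows that $\gamma_n$ has multiplicity $1$ for large $n$. The same holds for $c_n$. Indeed, $c_\infty$ differs from at least one of $\gamma_\infty,\bar\gamma_\infty$, and $c_n$ has linking number $\frac12$ with both $\gamma_n$ and $\bar\gamma_n$.

By (\ref{E:length}), $\ell_n\to|\gamma_\infty|$ and $|c_n|\to|c_\infty|$. These limits differ by Lemma \ref{L:gap}. Hence $\gamma_\infty,\bar\gamma_\infty,c_\infty$ are three different elements of $\Q$, and
$$\rho_\infty=\frac{|c_\infty|-|\gamma_\infty|}{2|\gamma_\infty|}\ne0 .$$
For any two of these three elements, with $\alpha_n$ taken among $\gamma_n,\bar\gamma_n,c_n$, the number $k_n$ of Lemma \ref{L:link} is $\frac12$ for large $n$.

Choose $\#\Q+1$ different fractions $p/q$ strictly between $0$ and $\rho_\infty$. For each of them and for large $n$, Proposition \ref{P:twist} gives a closed geodesic $\sigma_n$ of type $(p,q)$. The corresponding constants $\eta_n$ have a positive limit. The geodesic $\sigma_n$ crosses $\gamma_n$ exactly $2q$ times. So, along a common subsequence, each of these sequences follows some $b\in\Q$, with multiplicities $m_n$. Three values of $b$ are excluded.

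\begin{itemize}
\item[-] Suppose that $b=\gamma_\infty$. Then $\bar u(\sigma_n)=\lk(\sigma_n,c_n)=m_n/2$. By (\ref{E:type}), $m_n=p+q$ and $w(\sigma_n)=p$. By (\ref{E:length}), $|\sigma_n|-(p+q)\ell_n\to0$. This contradicts a).
\item[-] Suppose that $b=c_\infty$. Then $u(\sigma_n)=\bar u(\sigma_n)=m_n/2$. So $m_n=q$, $w(\sigma_n)=0$ and $|\sigma_n|-q|c_n|\to0$. This contradicts b).
\item[-] Suppose that $b=\bar\gamma_\infty$. Then $u(\sigma_n)=\lk(\sigma_n,c_n)=m_n/2$. So $p=0$, which is false.
\end{itemize}

Lemma \ref{L:link} therefore applies to each of $u(\sigma_n)$, $\bar u(\sigma_n)$ and $\lk(\sigma_n,c_n)$. Each is $m_n$ times a number that depends only on $b$ and $n$. By (\ref{E:type}), the fraction $p/q$ is then determined by $b$ and $n$. But two of our fractions have the same $b$. This contradiction shows that $\Q$ is infinite when $X$ has no sharp point.

\subsection{The case where $X$ has a sharp point}

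Recall that quasigeodesics can be concatenated arbitrarily at a sharp point. In all but one of the cases below we show that $X$ is branched, which suffices by Lemma \ref{L:branch}.

\subsubsection{The case of at least three sharp points}

Let $\alpha,\beta$ be shortest paths from one sharp point to two others. The closed quasigeodesics $\alpha\bar\alpha$ and $\alpha\bar\alpha\beta\bar\beta$ are different and share an arc.

\subsubsection{The case of exactly one sharp point}

Call this point $o$. Apply the min-max principle to the sweepouts of $X_n$ by loops based at $o$. It gives a geodesic loop at $o$. Its length is bounded above by Proposition \ref{P:LNR}. It is at least $2\max d_n(o,\cdot)$, because a sweepout covers the sphere.

Take a limit of these loops and stop it at its first return to $o$. We obtain a quasigeodesic loop $\alpha$. The closed quasigeodesics $\alpha$ and $\alpha\bar\alpha$ share an arc. If they were equal, then comparing the arcs between consecutive visits to $o$ would give $\alpha=\bar\alpha$. The midpoint of $\alpha$ would then be a second sharp point. So $X$ is branched.

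\subsubsection{The case of exactly two sharp points}

Call them $o$ and $o'$, with total angles $\theta\le\theta'\le\pi$. Cut $X$ along a shortest path $\alpha$ from $o$ to $o'$. We obtain a bigon $D$ with two geodesic sides of length $|\alpha|$ and with angles $\theta$ and $\theta'$.

\medskip

Suppose first that $\theta=\theta'=\pi$. By Alexandrov's gluing theorem \cite{Ale}, two copies of $D$ form a convex surface $\widetilde X$, the double cover of $X$ ramified at $o$ and $o'$. It has no sharp point, so $\Q(\widetilde X)$ is infinite by Section \ref{S:nosharp}. Its closed quasigeodesics project to closed quasigeodesics of $X$. The ramification points are not vertices of $\widetilde X$, so a lift can be continued through them in at most one way. The projection $\Q(\widetilde X)\to\Q(X)$ is thus at most two-to-one, and $\Q(X)$ is infinite.

\medskip

Suppose now that $\theta<\pi$. It is enough to find a quasigeodesic $\beta$ from $o$ to $o'$ that is not contained in $\alpha$. Indeed, $\beta\bar\alpha$ and $\alpha\bar\alpha$ then show that $X$ is branched. So we may suppose that $\alpha$ is the only shortest path from $o$ to $o'$. Fix an interior point $x$ of $D$. For some $\delta>0$, all paths of $D$ from $o$ to $o'$ through $x$ have length at least $|\alpha|+2\delta$.

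We use Alexandrov's polyhedral approximation \cite{Ale}. Subdivide $D$ into small geodesic triangles, replace them by flat triangles with the same sides, and round off the interior vertices. This gives disks $D_n\to D$ of nonnegative curvature, with two sides of length $|\alpha|$. Flattening does not increase angles. So the boundary of $D_n$ is convex, and its angles at $o,o'$ are at most $\theta,\theta'$.

Apply Birkhoff's min-max procedure to the homotopies between the two sides, among paths from $o$ to $o'$ in $D_n$. The shortening process stays in $D_n$ by convexity. Each homotopy covers $D_n$, so the min-max value is at least $|\alpha|+\delta$ for large $n$. It is bounded above by Proposition \ref{P:LNR}. We obtain geodesics $\beta_n$ from $o$ to $o'$ through the interior of $D_n$. A subsequence converges to a curve $\beta$ in $D$.

Gluing the two sides of $D_n$ together gives convex surfaces that converge to $X$. By Proposition \ref{P:qg} iv), $\beta$ projects to a quasigeodesic of $X$ of length at least $|\alpha|+\delta$. It remains to prove that $\beta$ is not contained in $\partial D$.

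For this we glue differently. Take a plane triangle with a side of length $|\alpha|$ and adjacent angles $\pi-\theta/2$ and $\theta/4$. Double it and cut along that side. We get a bigon $D'$ with angles $2\pi-\theta$ and $\theta/2$. Glue $D'$ to $D_n$ and to $D$, with its larger angle at $o$. By the gluing theorem we obtain convex surfaces $D_n\cup D'\to D\cup D'$. Hence $\beta$ is also a quasigeodesic of $D\cup D'$.

In this surface, neither $o$ nor an interior point of a side of $D$ is a vertex. At $o$, the bigon $D$ occupies an angle less than $\pi$. So $\beta$ cannot pass through $o$ at an interior time, and it cannot turn back inside a side.

If $\beta$ were contained in $\partial D$, it would run along a side to $o'$. Being longer than $\alpha$, it would then run along a side back to $o$. It would reach $o$ at an interior time, since it ends at $o'$. This is impossible. So $X$ is branched, and Theorem \ref{T:main} is proved. \qed

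\end{document}
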